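\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathpazo}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\id}{\mathsf{id}}

\newtheorem{thm}{Theorem}
\newtheorem*{introthm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\definition}{\textbf}

\begin{document}
\title{Tight spans, tropical eigenfunctions and commensurator superrigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a superrigidity theorem for actions on metric spaces of finite combinatorial dimension, such as finite-dimensional injective spaces and Helly graphs of bounded valence. Let $\Lambda$ be a cocompact lattice in a simple Lie group of any rank. If an isometric action of $\Lambda$ on such a space extends to a dense commensurating group, then $\Lambda$ has bounded orbits. More generally, let $G$ be semisimple and $H$ totally disconnected. Any action of an irreducible cocompact lattice in $G\times H$ on a finite-dimensional injective space has an orbit on which it extends continuously to $H$. In place of strict convexity or walls, the proof uses Isbell conjugation and tropical linear algebra.
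\end{abstract}

\tableofcontents

\section*{Introduction}
This paper is about whether the superrigidity theorems for lattices in products, and for commensurators, remain true when the target is an injective metric space. Every group acts on the injective hull of each of its Cayley graphs, so some hypothesis is needed. We show that finite dimension is enough. This introduction describes the spaces in question, then the results, and then the tropical idea behind the proof.

\subsection*{Combinatorial dimension}
A metric space is \definition{injective} if $1$-Lipschitz maps into it always extend from subspaces. Every metric space has a smallest injective extension, its injective hull or \definition{tight span}~\cite{Isbell,Dress}. The \definition{combinatorial dimension} of a space is the supremum of the dimensions of the tight spans of its finite subsets. For an injective space it is bounded by the topological dimension~\cite{DescombesLang}.

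Many of the spaces used in geometric group theory have finite combinatorial dimension, after a suitable choice of metric. Examples are trees, finite-dimensional CAT(0) cube complexes, Euclidean buildings of classical type, hyperbolic graphs of bounded valence and Helly graphs with cliques of bounded size; see~\cite{HaettelOsajda}. In particular every \definition{Helly group}, meaning a group acting properly and cocompactly on a Helly graph, acts properly on such a space. Hyperbolic groups, cocompactly cubulated groups, Garside groups and Artin groups of type FC are all Helly~\cite{HellyGroups,HuangOsajda}. Haettel and Osajda~\cite{HaettelOsajda} and Haettel~\cite[Section~13]{Haettel} have asked which spaces and groups are finite dimensional in this sense, with lattices in Lie groups as a test case.

\subsection*{Superrigidity}
Margulis~\cite{Margulis} proved superrigidity for linear representations of irreducible lattices in products and of dense commensurators. There are two families of metric generalizations. The first relies on strict convexity: Monod~\cite{Monod} treated CAT(0) spaces, and Gelander, Karlsson and Margulis~\cite{GKM} treated uniformly convex Busemann spaces. The second relies on walls: Chatterji, Fern\'os and Iozzi~\cite{CFI} treated finite-dimensional CAT(0) cube complexes, Fioravanti~\cite{Fioravanti} treated median spaces of finite rank, and Chatterji and Messaci~\cite{ChatterjiMessaci} have recently treated median spaces with a separation property. Injective spaces are modelled on the $\ell_\infty$ norm and in general have neither feature.

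Our main result is the following (Theorem~\ref{Thm:Main}). Throughout, locally compact groups are second countable and actions are isometric.

\begin{introthm}
Let $G$ be a connected semisimple Lie group with trivial centre and no compact factors, and let $H$ be a totally disconnected locally compact group. Let $\Gamma$ be a cocompact lattice in $G\times H$ which projects densely to $H$ and to each simple factor of $G$. If $\Gamma$ acts on an injective space of finite combinatorial dimension, then there is an orbit on which the action factors through a continuous action of $H$.
\end{introthm}

The case we have most in mind is that of commensurators (Corollary~\ref{Cor:Commensurator}). Recall that a subgroup is \definition{commensurated} if it is commensurable with all of its conjugates.

\begin{introthm}
Let $\Lambda$ be a cocompact lattice in a connected non-compact simple Lie group $G$ with trivial centre. Suppose that $\Lambda$ is a commensurated subgroup of a group $\Gamma$, and that the inclusion $\Lambda\to G$ extends to a homomorphism $\Gamma\to G$ with non-discrete image. Then $\Lambda$ has bounded orbits whenever $\Gamma$ acts on a metric space of finite combinatorial dimension.
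\end{introthm}

There is no assumption on the rank of $G$. For example, take a cocompact arithmetic surface group $\Lambda<\PSL_2(\R)$ and an elliptic element $g$ of infinite order in its commensurator. Let $\Gamma$ be the HNN extension of $\Lambda$ in which the stable letter acts on $\Lambda\cap g^{-1}\Lambda g$ as $g$ does. The group $\Lambda$ acts properly and cocompactly on a CAT(0) square complex. Once the stable letter is required to act as well, $\Lambda$ has bounded orbits on every space of finite combinatorial dimension.

The closest earlier result concerns groups of this kind. Hughes and Valiunas~\cite{HughesValiunas} constructed a lattice in the product of $\PSL_2(\R)$ with the automorphism group of a tree which acts geometrically on an injective space but is not biautomatic, and so is not Helly. By Corollary~\ref{Cor:Helly}, no lattice as in the main theorem, with $G$ non-trivial, is even a subgroup of a Helly group. Nor can it act metrically properly on any space of finite combinatorial dimension, whether or not the action is cocompact.

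We do not treat non-uniform lattices. For a lattice in a single simple group, we only consider actions which extend to a dense commensurating group.

\subsection*{Isbell conjugation}
The suprema of functions of the form $d({-},y)-c$ are the fixed points of a Galois connection, the Isbell conjugation. They form a directed version of the tight span~\cite{HiraiKoichi}, and Willerton~\cite{Willerton} showed that this is a categorical completion and so a module over a tropical semiring. We use the version with real scalars, enlarged by pointwise limits, and call its elements \emph{closed functions}.

Two properties matter. A supremum of closed functions is closed, so a random closed function can be replaced by a deterministic one. And in dimension $N$, the maximum of finitely many closed functions which decrease in a common direction is the maximum of just $N$ of them. The second property will show that the suprema we need are finite.

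Suppose that the action grows linearly along a subgroup $\SL_2(\R)$ of $G$. A spectral gap shows that the growth has bounded fluctuations. The two properties then produce a field of closed functions which transforms exactly like a multiple of the Busemann function of the hyperbolic plane. From it we recover the exact geometry of the circle at infinity, and a circle has infinite combinatorial dimension.

Several steps adapt familiar ideas. Discounted suprema go back at least to Rota and Strang~\cite{RotaStrang}. Invariant measures on spaces of horofunctions are used by Karlsson and Ledrappier~\cite{KarlssonLedrappier}, and averaging along a centralizer is used by Brown, Fisher and Hurtado~\cite{BFH}. Lemma~\ref{Lem:Rank} is a bound on tropical rank in the sense of~\cite{DSS}. The deep external inputs are the local spectral gap theorem~\cite{BISG} and the arithmeticity theorems of Margulis.

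\section{Combinatorial dimension, briefly}
In this section we recall the inequality of Dress, which is our only use of finite dimension. We then show that it rules out unbounded sublinear growth.

\subsection{The inequality of Dress}
A \definition{derangement} is a permutation with no fixed points, and a \definition{pairing} is a derangement of order two. Fix $N\ge 1$. We say that a pseudo-metric $d$ satisfies $(\mathrm D_N)$ if, for every family of $2N+2$ points $p_i$, repetitions allowed, and every pairing $\iota$ of the indices, there is a derangement $\kappa\ne\iota$ with
\[
 \sum_i d(p_i,p_{\kappa(i)})\ge\sum_i d(p_i,p_{\iota(i)}).
\]
Dress showed that a metric space has combinatorial dimension at most $N$ if and only if this holds for families of distinct points; see~\cite{Dress} and~\cite[Theorem~4.1]{DescombesLang}.

Repeated points cause no trouble. If two equal points are not partners, we interchange them. If they are partners, we pair them instead with the two members of another pair and use the triangle inequality. So if a group $\Gamma$ acts on a space of combinatorial dimension at most $N$, with base point $x_0$, then
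\[
 d(\gamma,\gamma'):=d(\gamma x_0,\gamma'x_0)
\]
is a left-invariant pseudo-metric on $\Gamma$ satisfying $(\mathrm D_N)$.

The basic example which fails $(\mathrm D_N)$ is the regular $(2N+2)$-gon on a circle, where the antipodal pairing beats every other derangement.

\subsection{Sublinear growth}
For actions on graphs, a stronger form of the next lemma is proved in~\cite{HaettelOsajda}.

\begin{lemma}
\label{Lem:Sublinear}
Let $d$ be a left-invariant pseudo-metric satisfying $(\mathrm D_N)$ on a finitely generated group. Write $m_n$ for the maximum of $d(1,\gamma)$ over elements of word length at most $n$. If $m_n=o(n)$ then $d$ is bounded.
\end{lemma}
\begin{proof}
For $\delta>0$ the sequence $m_n-\delta n$ attains its maximum $M$. For all but countably many $\delta$ it does so at a unique $n$. We fix such a $\delta$ and show that $n\le 2N$.

Suppose that $n\ge 2N+1$. Choose $s_1,\dots,s_n$, each a generator, an inverse of a generator or the identity, with $d(1,s_1\cdots s_n)=m_n$. For $0\le i\le N$, give the point $x_i:=(s_1\cdots s_i)^{-1}$ weight $i$ and the point $y_i:=s_{i+1}\cdots s_n$ weight $n-i$. Two of these points with weights $k$ and $k'$ are at distance at most $m_{k+k'}\le M+\delta(k+k')$. The last inequality is strict unless $k+k'=n$. This happens only for the pairs $\{x_i,y_i\}$, and for them $d(x_i,y_i)=M+\delta n$. So the pairing $x_i\leftrightarrow y_i$ strictly beats every other derangement, contradicting $(\mathrm D_N)$.

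Thus $m_k-\delta k\le m_{2N}$ for all $k$. Letting $\delta\to0$ gives $m_k\le m_{2N}$.
\end{proof}

\section{Closed functions}
In this section we define closed functions and the separation between two of them, and we translate $(\mathrm D_N)$ into these terms. Here $\Gamma$ is a countable group and $d$ is a left-invariant pseudo-metric on it satisfying $(\mathrm D_N)$.

\subsection{Definitions}
A function $\Gamma\to\R$ is \definition{closed} if it is a pointwise limit of finite maxima of functions $d({-},y)-c$, with $y\in\Gamma$ and $c\in\R$. We write $\CC$ for the set of closed functions, with the topology of pointwise convergence. Closed functions are $1$-Lipschitz, so $\CC$ is metrizable and $f\mapsto f(1)$ is a proper map on it. The group acts on $\CC$ by $(\gamma f)(z):=f(\gamma^{-1}z)$. The set $\CC$ is stable under adding constants and under finite-valued suprema of countable families.

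For a non-empty finite set $E\subset\Gamma$, the \definition{Isbell conjugate} of $f$ relative to $E$ is
\[
 f^E(y):=\max_{z\in E}\bigl(d(z,y)-f(z)\bigr).
\]
If $f$ is closed then conjugating twice recovers it:
\begin{equation}
\label{Eqn:Closed}
 f(z)=\sup_{y\in\Gamma}\bigl(d(z,y)-f^E(y)\bigr)\qquad\text{for all }z\in E.
\end{equation}
The inequality $\ge$ is immediate. For the other, approximate $f$ within $\epsilon$ on $E$ by a finite maximum, and take a term $d({-},y)-c$ which attains that maximum at $z$. Then $f^E(y)\le c+\epsilon$ and $d(z,y)-c\ge f(z)-\epsilon$.

For $f,f'\in\CC$ put
\[
 \rho_E(f,f'):=\sup_{y,y'\in\Gamma}\bigl(d(y,y')-f^E(y)-f'^E(y')\bigr).
\]
This is a real number which decreases as $E$ grows. By the triangle inequality it is at most $f(z)+f'(z)$ for each $z\in E$. We define the \definition{separation} of $f$ and $f'$ to be
\[
 \rho(f,f'):=\inf_E\rho_E(f,f')\in[-\infty,\infty).
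\]
It is symmetric, Borel and $\Gamma$-invariant, and it satisfies
\begin{equation}
\label{Eqn:Separation}
 \rho(f+c,f'+c')=\rho(f,f')+c+c',\qquad \rho(f,f')\le\inf_{z}\bigl(f(z)+f'(z)\bigr).
\end{equation}

\subsection{Two consequences of finite dimension}
The first lemma deals with finite separations.

\begin{lemma}
\label{Lem:DressForRho}
Let $f_0,\dots,f_{2N+1}\in\CC$, with $\rho(f_i,f_j)$ finite for $i\ne j$. For every pairing $\iota$ there is a derangement $\kappa\ne\iota$ with $\sum_i\rho(f_i,f_{\kappa(i)})\ge\sum_i\rho(f_i,f_{\iota(i)})$.
\end{lemma}
\begin{proof}
Given $\epsilon>0$, choose $E$ with $\rho_E(f_i,f_j)\le\rho(f_i,f_j)+\epsilon$ for all $i\ne j$. For each pair $\{i,j\}$ of $\iota$, choose $y_i$ and $y_j$ attaining the supremum in $\rho_E(f_i,f_j)$ to within $\epsilon$. Then the quantity
\[
 d(y_i,y_j)-f_i^E(y_i)-f_j^E(y_j)
\]
is at most $\rho(f_i,f_j)+\epsilon$ for all $i\ne j$, and at least $\rho(f_i,f_j)-\epsilon$ on the pairs of $\iota$. The terms $f_i^E(y_i)$ contribute the same amount to the sum along any derangement. Apply $(\mathrm D_N)$ to the points $y_i$ and let $\epsilon\to0$. As there are finitely many derangements, one of them works for arbitrarily small $\epsilon$.
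\end{proof}

The second lemma deals with separation $-\infty$.

\begin{lemma}
\label{Lem:Rank}
Let $f_0,\dots,f_N\in\CC$, with $\rho(f_i,f_j)=-\infty$ for $i\ne j$, and let $z_0,\dots,z_N\in\Gamma$. Then the identity is not the unique permutation maximizing
\[
 S(\sigma):=\sum_i f_{\sigma(i)}(z_i).
\]
\end{lemma}
\begin{proof}
Let $K$ bound all the numbers $d(z_i,z_j)$ and $|f_j(z_i)|$. Take $B>(4N+4)(K+1)$ and $0<\epsilon<1$. Choose a finite set $E$ containing the $z_i$ such that $\rho_E(f_i,f_j)\le-B$ for $i\ne j$. By~\eqref{Eqn:Closed} there are points $y_j$ such that, with $c_j:=f_j^E(y_j)$,
\begin{align*}
 d(z_j,y_j)-c_j&\ge f_j(z_j)-\epsilon,\\
 d(z_i,y_j)-c_j&\le f_j(z_i),\\
 d(y_i,y_j)-c_i-c_j&\le-B\qquad(i\ne j).
\end{align*}
Apply $(\mathrm D_N)$ to the pairing $z_j\leftrightarrow y_j$. We obtain a different derangement $\kappa$ whose sum of distances, reduced by $2\sum_jc_j$, is at least $2S(\id)-(2N+2)\epsilon$.

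Each $y_j$ occurs in exactly two terms of that sum. If $\kappa$ sent some $y_i$ to some $y_j$, the reduced sum would be at most $(2N+1)K-B$, which is too small. So $\kappa$ interchanges the $y$'s with the $z$'s. The reduced sum is then at most $S(\sigma)+S(\tau)$ for two permutations which are not both the identity. Hence
\[
 S(\sigma)+S(\tau)\ge 2S(\id)-(2N+2)\epsilon.
\]
For small $\epsilon$ this is impossible if the identity is the unique maximizer.
\end{proof}

\begin{cor}
\label{Cor:NSuffice}
If $f_1,\dots,f_k\in\CC$ have pairwise separation $-\infty$, then $\max_jf_j$ is the maximum of at most $N$ of them.
\end{cor}
\begin{proof}
Take a minimal subfamily with the same maximum. Each member $f_i$ is strictly larger than all the other members at some point $z_i$. Any $N+1$ members would therefore contradict Lemma~\ref{Lem:Rank}.
\end{proof}

\section{Drift along a simple factor}
In this section we set up the dynamics and state the theorem which drives the paper. We then obtain two estimates from the fact that the factors of a product commute.

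\subsection{The setting}
\label{Section:Setting}
In this section and the next two we assume the following.
\begin{itemize}
\item $G$ is a connected non-compact simple Lie group with trivial centre, and $H$ is any locally compact group.
\item $\Gamma$ is a cocompact lattice in $\Omega:=G\times H$. Its projection to $G$ is dense and acts on the Lie algebra, in some basis, by matrices with algebraic entries.
\item $d$ is a left-invariant pseudo-metric on $\Gamma$ satisfying $(\mathrm D_N)$.
\end{itemize}

Choose a relatively compact Borel fundamental domain $\DD\subset\Omega$. For $x\in\Omega$ let $\fl x$ be the element of $\Gamma$ with $x\in\fl x\DD$, and put
\[
 D(x,y):=d(\fl x,\fl y),\qquad m(g):=\sup_{x\in\Omega}D(x,xg).
\]
The function $m$ on $\Omega$ is symmetric and subadditive. It is bounded on compact sets, because $\fl x^{-1}\fl{xg}\in\DD g\DD^{-1}$. Changing $\DD$ changes $m$ by a bounded amount. For $g\in G$ we write $|g|$ for the distance by which $g$ moves a base point of the symmetric space.

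\begin{thm}
\label{Thm:Sublinear}
Under these assumptions $m(g)=o(|g|)$ as $g\to\infty$ in $G$.
\end{thm}

The closure of the projection of $\Gamma$ to $H$ is cocompact in $H$. As $H$ commutes with $G$, replacing $H$ by this closure changes $m|_G$ by a bounded amount. So we may assume that both projections are dense. Then $G$ and $H$ each act ergodically on $Z:=\Gamma\backslash\Omega$, with its invariant probability measure $\mu$. We identify functions on $Z$ with $\Gamma$-invariant functions on $\Omega$.

Fix a non-trivial homomorphism $\SL_2(\R)\to G$ and let $\SL_2(\R)$ act on $\Omega$ on the right through it. We write
\[
 a_t:=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
 n_s:=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
 w:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
and we write $k_\theta$ for the rotation through $\theta$. Note that $a_{-t}n_sa_t=n_{e^{-t}s}$. By Moore's theorem~\cite{Zimmer} the flow $a_t$ is ergodic on $Z$. The \definition{drift} is
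\[
 \lambda:=\lim_{t\to\infty}\frac1t\int_ZD(x,xa_t)\,d\mu(x)=\inf_{t>0}\frac1t\int_ZD(x,xa_t)\,d\mu(x),
\]
where the limit exists and equals the infimum by subadditivity. Our aim is to show that $\lambda=0$.

\subsection{The drift is uniform}
\begin{prop}
\label{Prop:Uniform}
We have $m(a_t)/t\to\lambda$ as $t\to\infty$. Moreover $D(x,xa_t)/t\to\lambda$ in $L^1(\mu)$.
\end{prop}
\begin{proof}
Fix a compact neighbourhood $V$ of the identity in $G$, and let $C_0$ bound $m$ on $V$. Fix $t>0$ and put $\phi(x):=D(x,xa_t)$. Choose a compact neighbourhood $W\subset V$ of the identity with $a_{-t}Wa_t\subset V$. Then $|\phi(xg)-\phi(x)|\le2C_0$ for $g\in W$.

Since $H$ is ergodic, the mean ergodic theorem gives convex combinations $\psi$ of $H$-translates of $\phi$ which are arbitrarily close to the constant $\int\phi$ in $L^2(\mu)$. Let $W'$ be a compact neighbourhood of the identity in $H$. The image in $Z$ of normalized Haar measure on $xWW'$ has a density which is bounded independently of $x$. So we can choose $\psi$ whose average over $xWW'$ is at most $\int\phi+1$ for \emph{every} $x$. As $W$ commutes with $H$, we can drop the average over $W$ at a cost of $2C_0$. This gives a compactly supported probability measure $\beta$ on $H$ with
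\[
 \int_H\phi(xh)\,d\beta(h)\le\int_Z\phi\,d\mu+1+2C_0\qquad\text{for all }x.
\]
For $h\in H$ and any positive integer $k$, the triangle inequality gives
\[
 D(x,xa_{kt})\le2m(h)+\sum_{j=0}^{k-1}\phi(xa_{jt}h).
\]
Integrate against $\beta$, take the supremum over $x$ and let $k\to\infty$. As $m$ is locally bounded, we find that
\[
 \limsup_{s\to\infty}\frac{m(a_s)}s\le\frac1t\Bigl(\int_Z\phi\,d\mu+1+2C_0\Bigr).
\]
The right-hand side tends to $\lambda$ as $t\to\infty$. Both claims now follow, because $D(x,xa_t)\le m(a_t)$ and the mean of $D(x,xa_t)$ is at least $\lambda t$.
\end{proof}

\subsection{Concentration}
We use the following theorem of Boutonnet, Ioana and Salehi Golsefidy.

\begin{thm}[{\cite[Theorem~A]{BISG}}]
\label{Thm:BISG}
Let $\Delta$ be a dense subgroup of a connected simple Lie group $G$, such that $\Ad(\Delta)$ has algebraic entries in some basis. Let $B\subset G$ be a relatively compact measurable set with non-empty interior. Then there are a finite set $\Sigma\subset\Delta$ and a constant $K$ such that
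\[
 \|\phi\|_{L^2(B)}\le K\sum_{\gamma\in\Sigma}\|\phi(\gamma^{-1}{-})-\phi\|_{L^2(B)}
\]
for all $\phi\in L^2(G)$ with $\int_B\phi=0$.
\end{thm}

\begin{cor}
\label{Cor:Concentration}
For each $C\ge0$ there is a $K$ with the following property. If $f$ is a bounded Borel function on $Z$ with $|f(xh)-f(x)|\le2m(h)+2C$ for all $x\in Z$ and $h\in H$, then $\int_Z|f-c|^2\,d\mu\le K$ for some constant $c$.
\end{cor}
\begin{proof}
Choose compact sets $B\subset G$ and $B'\subset H$, with $B$ having non-empty interior and $\DD\subset B\times B'$. Put $\phi(g):=f(g,1)$, and let $c$ be its mean over $B$. For $\gamma=(\gamma_G,\gamma_H)\in\Gamma$ we have $\phi(\gamma_G^{-1}g)=f(g,\gamma_H)$, so
\[
 |\phi(\gamma_G^{-1}g)-\phi(g)|\le2m(\gamma_H)+2C.
\]
Apply Theorem~\ref{Thm:BISG} to $\phi-c$, cut off outside a large compact set. This bounds $\|\phi-c\|_{L^2(B)}$ independently of $f$. Finally, $|f(g,h)-\phi(g)|$ is bounded independently of $f$ for $h\in B'$.
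\end{proof}

\section{Tropical eigenfunctions}
\label{Section:Eigen}
In this section we suppose that $\lambda>0$ and construct an eigenfunction for the upper triangular group. We build approximate eigenfunctions, pass to a random eigenfunction, and then take a supremum to remove the randomness.

Let $P$ be the group of upper triangular matrices in $\SL_2(\R)$ with positive diagonal entries. Define the character $\chi(p):=2\lambda\log p_{11}$, so that $\chi(a_t)=\lambda t$ and $\chi(n_s)=0$.

\begin{thm}
\label{Thm:Eigen}
If $\lambda>0$ then there is a measurable $\Gamma$-equivariant map $F\colon\Omega\to\CC$ such that, for each $p\in P$,
\[
 F(xp)=F(x)+\chi(p)\qquad\text{for almost every }x.
\]
\end{thm}

\subsection{Approximate eigenfunctions}
We first need a continuous substitute for the map $x\mapsto d({-},\fl x)$.

\begin{lemma}
\label{Lem:Phi}
There are a $\Gamma$-equivariant map $\Phi\colon\Omega\to\CC$ and a constant $C$ such that $\|\Phi(x)-d({-},\fl x)\|_\infty\le C$ for all $x$, and $\sup_x\|\Phi(xg)-\Phi(x)\|_\infty\to0$ as $g\to1$.
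\end{lemma}
\begin{proof}
Let $Q$ be a compact neighbourhood of $\overline\DD$. Let $M$ bound $d(1,\gamma)$ over the finitely many $\gamma$ with $\gamma Q\cap Q\ne\emptyset$. Choose a continuous function $\eta\colon\Omega\to[0,M+1]$ which equals $M+1$ on $\DD$ and vanishes outside $Q$. Define
\[
 \Phi(x):=\max\bigl\{d({-},\gamma)+\eta(\gamma^{-1}x)\bigm|\gamma\in\Gamma,\ \gamma^{-1}x\in Q\bigr\}.
\]
The first claim holds with $C=2M+1$. A term with $\eta(\gamma^{-1}x)<1$ is everywhere smaller than the term with $\gamma=\fl x$, so it can be ignored. The second claim therefore follows from the uniform continuity of $\eta$.
\end{proof}

For $\epsilon>0$, and a time $T=T(\epsilon)\ge1/\epsilon$ to be chosen below, define
\[
 F_\epsilon(x):=\sup_{t\ge0}\bigl(\Phi(xa_t)-\lambda t-\epsilon|t-T|\bigr).
\]
By Proposition~\ref{Prop:Uniform}, only a bounded range of $t$ contributes, uniformly in $x$. Thus $F_\epsilon$ is a continuous equivariant map $\Omega\to\CC$, and $f_\epsilon(x):=F_\epsilon(x)(\fl x)$ is a bounded function on $Z$.

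\begin{lemma}
\label{Lem:Approx}
The times $T(\epsilon)$ can be chosen so that the following hold.
\begin{enumerate}
\item There are constants $c_\epsilon$ such that $\int_Z|f_\epsilon-c_\epsilon|^2\,d\mu$ is bounded independently of $\epsilon$.
\item For each $p\in P$ and $z\in\Gamma$, the function $x\mapsto F_\epsilon(xp)(z)-F_\epsilon(x)(z)-\chi(p)$ tends to zero in measure on $\DD$ as $\epsilon\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $h\in H$ we have $xha_t=xa_th$, so $\|F_\epsilon(xh)-F_\epsilon(x)\|_\infty\le m(h)+2C$. Closed functions are $1$-Lipschitz, so $|f_\epsilon(xh)-f_\epsilon(x)|\le2m(h)+2C$. The first part now follows from Corollary~\ref{Cor:Concentration}, whatever the choice of $T$.

Call $x$ \emph{good} if, at every $z$ with $d(z,\fl x)\le1/\epsilon$, the supremum defining $F_\epsilon(x)(z)$ is unchanged when restricted to $t\ge T/2$. At such a $z$, a term with $t\le T/2$ is at most
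\[
 1/\epsilon+C+\sup_{t\le T}\bigl(m(a_t)-\lambda t\bigr)-\epsilon T/2,
\]
whereas the term with $t=T$ is at least
\[
 -1/\epsilon-C+D(x,xa_T)-\lambda T.
\]
By Proposition~\ref{Prop:Uniform} we can take $T$ so large that the good points have measure at least $1-\epsilon$ in $Z$.

Now fix $p=n_ra_s$. For $t\ge T/2$ we have $xpa_t=xa_{s+t}n_{e^{-s-t}r}$, and the last factor tends to the identity uniformly as $\epsilon\to0$. So by Lemma~\ref{Lem:Phi},
\[
 \Phi(xpa_t)-\lambda t-\epsilon|t-T|\le\Phi(xa_{s+t})-\lambda(s+t)-\epsilon|s+t-T|+\lambda s+o(1),
\]
uniformly in $x$ and in $t\ge T/2$. For small $\epsilon$, any given $z$ is within $1/\epsilon$ of both $\fl x$ and $\fl{xp}$ for all $x\in\DD$. If $xp$ is good we therefore get
\[
 F_\epsilon(xp)(z)\le F_\epsilon(x)(z)+\chi(p)+o(1).
\]
If $x$ is good, the same argument applied to $p^{-1}$ gives the reverse inequality.
\end{proof}

\subsection{A random eigenfunction}
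Let $Y:=\Gamma\backslash(\Omega\times\CC)$. This is a locally compact metrizable bundle over $Z$, and $P$ acts on it continuously by
\[
 [x,f]\,p:=[xp,f+\chi(p)].
\]
Define $u\colon Y\to\R$ by $u[x,f]:=f(\fl x)$. The sets $\{|u|\le r\}$ are relatively compact. Averaging with a partition of unity on $\Omega$ shows that $u$ is within a constant of a continuous function.

\begin{prop}
\label{Prop:Random}
There is a $P$-invariant probability measure $\nu$ on $Y$ which projects to $\mu$, is ergodic for the flow $a_t$, and has $u\in L^1(\nu)$.
\end{prop}
\begin{proof}
Let $\nu_\epsilon$ be the image of $\mu$ under $x\mapsto[x,F_\epsilon(x)-c_\epsilon]$. By the first part of Lemma~\ref{Lem:Approx}, the integrals $\int u^2\,d\nu_\epsilon$ are bounded. So along a sequence $\epsilon\to0$ the measures converge weakly to a probability measure $\nu$, which projects to $\mu$ and has $u\in L^2(\nu)$.

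Let $\psi$ be a compactly supported continuous function on $Y$ and let $p\in P$. Since $\mu$ is invariant, $\int\psi(yp)\,d\nu_\epsilon(y)-\int\psi\,d\nu_\epsilon$ is the mean over $x\in\DD$ of
\[
 \psi\bigl[xp,F_\epsilon(x)+\chi(p)-c_\epsilon\bigr]-\psi\bigl[xp,F_\epsilon(xp)-c_\epsilon\bigr].
\]
The lift of $\psi$ to $\overline\DD p\times\CC$ has compact support, so it is uniformly continuous. By the second part of Lemma~\ref{Lem:Approx} the mean tends to zero. Hence $\nu$ is $P$-invariant.

As $\mu$ is $P$-ergodic, almost every $P$-ergodic component of $\nu$ projects to $\mu$, and $u$ is integrable for almost every component. We replace $\nu$ by such a component. It is ergodic for $a_t$ by Mautner's lemma, which says that an $a_t$-invariant vector in a unitary representation of $P$ is $P$-invariant.
\end{proof}

\subsection{Removing the randomness}
\begin{proof}[Proof of Theorem~\ref{Thm:Eigen}]
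Disintegrate $\nu$ over $\mu$. This gives probability measures $\nu_x$ on $\CC$, for almost every $x\in\Omega$, with $\nu_{\gamma x}=\gamma_*\nu_x$. For each $p\in P$, the measure $\nu_{xp}$ is almost everywhere the translate of $\nu_x$ by $\chi(p)$. Define
\[
 F(x)(z):=\esssup_{f\sim\nu_x}f(z).
\]
This has the required equivariance. Since $\Gamma$ is countable, $F(x)$ is almost surely the supremum of an infinite sequence of independent samples from $\nu_x$. It is therefore closed provided that it is finite, and it is enough to check finiteness at $z=\fl x$.

Choose $x$ according to $\mu$, and then choose $f_1,\dots,f_k$ independently according to $\nu_x$. The law of $(x,f_1,\dots,f_k)$ is invariant under the diagonal action of $a_t$. Write
\[
 u_j(t):=u\bigl([x,f_j]a_t\bigr)=f_j(\fl{xa_t})+\lambda t,
\]
and put $I:=\int u^+\,d\nu$, where $u^+$ is the positive part of $u$. By the ergodic theorem, almost surely each $u_j^+$ has time average $I$, and $u_j(n)=o(n)$ along the integers.

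As $\lambda>0$, it follows that $f_j(\fl{xa_n})\to-\infty$ for every $j$. By~\eqref{Eqn:Separation} the $f_j$ have pairwise separation $-\infty$. By Corollary~\ref{Cor:NSuffice} their maximum is the maximum of at most $N$ of them. Consequently the time average of $\max_ju_j^+$ is almost surely at most $NI$. Applying the ergodic theorem to this maximum gives
\[
 \mathbb E\Bigl[\max_{j\le k}f_j(\fl x)^+\Bigr]\le NI.
\]
The bound does not depend on $k$. By monotone convergence $\int_ZF(x)(\fl x)^+\,d\mu\le NI$, so $F(x)$ is finite almost everywhere.
\end{proof}

\section{The drift vanishes}
In this section we show that the eigenfunction cannot exist, and we deduce Theorem~\ref{Thm:Sublinear}. We first compute the separations between its values. They turn out to be either all finite or all $-\infty$, and each case contradicts one of our two lemmas.

\subsection{The separation between two directions}
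Suppose that $\lambda>0$ and let $F$ be given by Theorem~\ref{Thm:Eigen}. Write $e_1$ for the first basis vector of $\R^2$. If $\ell,\ell'\in\SL_2(\R)$ satisfy $\ell'e_1=r\,\ell e_1$ with $r>0$, then $\ell^{-1}\ell'\in P$, and so
\begin{equation}
\label{Eqn:Homogeneous}
 F(x\ell')=F(x\ell)+2\lambda\log r\qquad\text{for almost every }x.
\end{equation}

\begin{lemma}
\label{Lem:Sine}
There is an $R\in[-\infty,\infty)$ such that, whenever $0<\theta'-\theta<\pi$,
\[
 \rho\bigl(F(xk_\theta),F(xk_{\theta'})\bigr)=R+2\lambda\log\sin(\theta'-\theta)\qquad\text{for almost every }x.
\]
\end{lemma}
\begin{proof}
The function $x\mapsto\rho(F(x),F(xw))$ is defined on $Z$. Since $a_tw=wa_{-t}$, replacing $x$ by $xa_t$ adds $\lambda t$ to the first argument and subtracts it from the second. By~\eqref{Eqn:Separation} the function is invariant under the flow. So it is almost everywhere equal to a constant $R$.

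Put $r:=\sin(\theta'-\theta)$, and let $\ell\in\SL_2(\R)$ have columns $k_\theta e_1$ and $r^{-1}k_{\theta'}e_1$. Then $k_\theta e_1=\ell e_1$ and $k_{\theta'}e_1=r\,\ell we_1$. By~\eqref{Eqn:Homogeneous},
\[
 F(xk_\theta)=F(x\ell)\qquad\text{and}\qquad F(xk_{\theta'})=F(x\ell w)+2\lambda\log r
\]
almost everywhere. The formula follows from~\eqref{Eqn:Separation}.
\end{proof}

\subsection{The two cases}
\begin{prop}
\label{Prop:ZeroDrift}
The drift $\lambda$ is zero.
\end{prop}
\begin{proof}
Suppose that $\lambda>0$. Take $F$ and $R$ as above, and put $\delta:=\pi/(2N+2)$.

Consider first the case that $R$ is finite. For a generic $x$ let $f_j:=F(xk_{j\delta})$ for $0\le j\le2N+1$. By Lemma~\ref{Lem:Sine}, for $i\ne j$ we have $-\infty<\rho(f_i,f_j)\le R$, with equality on the right exactly when $|i-j|=N+1$. So the antipodal pairing strictly beats every other derangement. This contradicts Lemma~\ref{Lem:DressForRho}.

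Consider now the case $R=-\infty$. For $0\le i,j\le N$ and a large time $T$, put
\[
 f_j:=F(xk_{\pi/2+j\delta}),\qquad x_i:=xk_{i\delta}a_T,\qquad z_i:=\fl{x_i}.
\]
By Lemma~\ref{Lem:Sine} the $f_j$ almost surely have pairwise separation $-\infty$. We estimate the matrix $f_j(z_i)$.

Let $\theta_{ij}:=\pi/2+(j-i)\delta$, which lies in $(0,\pi)$, and let $s_{ij}:=e^{-T}\cot\theta_{ij}$. A direct calculation gives
\[
 k_{\theta_{ij}}e_1=e^{T/2}\sin\theta_{ij}\cdot a_Tn_{s_{ij}}we_1.
\]
Write $U_s(x):=F(xn_sw)(\fl x)$, which is a measurable function on $Z$. By~\eqref{Eqn:Homogeneous}, almost surely
\[
 f_j(z_i)=U_{s_{ij}}(x_i)+\lambda T+2\lambda\log\sin\theta_{ij}.
\]
On $\DD$ we have $U_s(x)=F(xn_sw)(1)$. Translation is continuous for local convergence in measure, so $U_s\to U_0$ in measure as $s\to0$. Also, each map $x\mapsto x_i$ preserves $\mu$. So given $\epsilon>0$ we can choose $T$, and then a generic $x$, such that
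\[
 \bigl|f_j(z_i)-\bigl(U_0(x_i)+\lambda T\bigr)-2\lambda\log\cos\bigl((j-i)\delta\bigr)\bigr|<\epsilon\qquad\text{for all }i,j.
\]
The term $U_0(x_i)+\lambda T$ does not depend on $j$. The term $2\lambda\log\cos((j-i)\delta)$ vanishes for $i=j$ and is negative otherwise. So for small $\epsilon$ the identity is the unique permutation maximizing $\sum_if_{\sigma(i)}(z_i)$. This contradicts Lemma~\ref{Lem:Rank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Sublinear}]
By Propositions~\ref{Prop:Uniform} and~\ref{Prop:ZeroDrift} we have $m(a_t)=o(t)$. Let $\mathfrak a$ be a maximal split abelian subalgebra of the Lie algebra of $G$ which contains the generator of $a_t$. The formula
\[
 \|v\|:=\lim_{t\to\infty}\frac{m(\exp tv)}t
\]
defines a seminorm on $\mathfrak a$. Conjugation by a fixed element changes $m$ by a bounded amount, so the seminorm is invariant under the Weyl group. Its null space is non-zero, and the Weyl group acts irreducibly because $G$ is simple. Hence the seminorm vanishes. Expanding in a basis and using subadditivity gives $m(\exp v)=o(|v|)$ on $\mathfrak a$. The theorem follows from the Cartan decomposition, since $m$ is bounded on a maximal compact subgroup.
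\end{proof}

\section{Superrigidity}
In this section we prove the theorems stated in the introduction and give the application to Helly groups.

\subsection{Lattices in products}
\begin{thm}
\label{Thm:Main}
Let $G$ be a connected semisimple Lie group with trivial centre and no compact factors, and let $H$ be a totally disconnected locally compact group. Let $\Gamma<G\times H$ be a cocompact lattice which projects densely to $H$ and to each simple factor of $G$. Let $U<H$ be a compact open subgroup and put $\Lambda:=\Gamma\cap(G\times U)$. Suppose that $\Gamma$ acts on a non-empty metric space $X$ of finite combinatorial dimension.
\begin{enumerate}
\item The subgroup $\Lambda$ has bounded orbits in $X$.
\item If $X$ is injective then $\Lambda$ fixes a point $x_0$, and the action of $\Gamma$ on the orbit $\Gamma x_0$ factors through a continuous action of $H$.
\end{enumerate}
\end{thm}
\begin{proof}
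We begin with the algebraicity assumption of Section~\ref{Section:Setting}. The group $\Lambda$ is a cocompact lattice in $G\times U$, so it is finitely generated. Its image in $G$ is a cocompact lattice commensurated by the image of $\Gamma$, and it is commensurable with a product of irreducible lattices. Each of these either lies in a product of at least two simple factors, or lies in a single factor in which its commensurator is dense. In both cases it is arithmetic, by the theorems of Margulis~\cite[Chapter~IX]{Margulis}. The commensurator of an arithmetic lattice consists of algebraic points~\cite{Borel}. So the projection of $\Gamma$ to each simple factor has algebraic entries in the adjoint representation, in a suitable basis.

Let $d$ be an orbit pseudo-metric on $\Gamma$, and define $m$ on $G\times H$ as before. Apply Theorem~\ref{Thm:Sublinear} to each simple factor $G_i$, absorbing the other factors into the locally compact group. This shows that $m$ is sublinear on each $G_i$. For $\gamma=(g_1,\dots,g_r,h)\in\Lambda$ we have
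\[
 d(1,\gamma)\le\sum_im(g_i)+m(h)+O(1).
\]
Here $m(h)$ is bounded, as $h\in U$, and each $|g_i|$ is at most a constant times the word length of $\gamma$ in $\Lambda$. So $d$ grows sublinearly on $\Lambda$. By Lemma~\ref{Lem:Sublinear} it is bounded on $\Lambda$, which proves the first part.

A group with bounded orbits on an injective space has a fixed point~\cite[Proposition~1.2]{Lang}. Let $x_0$ be fixed by $\Lambda$. The orbit pseudo-metric of $x_0$ descends to $\Gamma/\Lambda$, which equals $H/U$ because $\Gamma$ is dense in $H$. On any two given cosets, each element of $H$ acts in the same way as some element of $\Gamma$. So this pseudo-metric is $H$-invariant. Its metric quotient is $\Gamma x_0$, and $H$ acts on it by isometries with open stabilizers, hence continuously.
\end{proof}

The group $H$ is allowed to be trivial. In that case the theorem says that an irreducible cocompact lattice in a product of at least two simple factors, such as $\PSL_2(\R)\times\PSL_2(\R)$, has bounded orbits on every space of finite combinatorial dimension.

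\subsection{Commensurators}
\begin{cor}
\label{Cor:Commensurator}
Let $\Lambda$ be a cocompact lattice in a connected non-compact simple Lie group $G$ with trivial centre. Let $\Gamma$ be a group containing $\Lambda$ as a commensurated subgroup, and suppose that the inclusion $\Lambda\to G$ extends to a homomorphism $\Gamma\to G$ with non-discrete image. If $\Gamma$ acts on a metric space $X$ of finite combinatorial dimension, then $\Lambda$ has bounded orbits. If $X$ is also non-empty and injective, then $\Lambda$ has a fixed point.
\end{cor}
\begin{proof}
The closure of the image of $\Gamma$ has a non-zero Lie algebra normalized by $\Lambda$. By the Borel density theorem the image is therefore dense. Passing to a subgroup which contains $\Lambda$, we may assume that $\Gamma$ is countable.

Let $H$ be the closure of the image of $\Gamma$ in the symmetric group of $\Gamma/\Lambda$, and let $U$ be the stabilizer in $H$ of the trivial coset. As $\Lambda$ is commensurated, its orbits on $\Gamma/\Lambda$ are finite. So $U$ is compact and open, and $H$ is totally disconnected and locally compact.

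Under the diagonal map $\Gamma\to G\times H$, the preimage of $G\times U$ is $\Lambda$, and the translates of $G\times U$ by $\Gamma$ cover $G\times H$. Thus $\Gamma$ embeds as a cocompact lattice with dense projections, and Theorem~\ref{Thm:Main} applies.
\end{proof}

Neither of the main hypotheses can be dropped. The group $\Gamma$ acts on its own injective hull, so finite dimension is needed. In rank one $\Lambda$ is hyperbolic, so it acts properly and cocompactly on a finite-dimensional injective space~\cite{Lang}, and the extension to $\Gamma$ is needed too. Also, the conclusion cannot be strengthened to boundedness of $\Gamma$, since the HNN extension in the introduction acts on its Bass--Serre tree.

\subsection{Helly groups}
\begin{cor}
\label{Cor:Helly}
Let $\Gamma$ and $\Lambda$ be as in Theorem~\ref{Thm:Main}, with $G$ non-trivial, or as in Corollary~\ref{Cor:Commensurator}. Then $\Gamma$ has no metrically proper action on a space of finite combinatorial dimension. Every homomorphism from $\Gamma$ to a Helly group sends $\Lambda$ to a finite subgroup.
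\end{cor}
\begin{proof}
The first statement holds because $\Lambda$ is infinite and has bounded orbits. A Helly group acts properly and cocompactly on a locally finite Helly graph. That graph has cliques of bounded size, so it has finite combinatorial dimension~\cite{HaettelOsajda}. The image of $\Lambda$ has bounded, and hence finite, orbits on the vertices. It is finite because the action is proper.
\end{proof}

\end{document}
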